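\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}

\newcommand\bbZ{\mathbb Z}
\newcommand\bbQ{\mathbb Q}
\newcommand\bbR{\mathbb R}
\newcommand\bbF{\mathbb F}
\newcommand\cA{\mathcal A}
\newcommand\cH{\mathcal H}
\newcommand\cP{\mathcal P}
\newcommand\bD{\mathbf D}
\newcommand\bF{\mathbf F}
\newcommand\fm{\mathfrak m}
\newcommand\sHom{\mathcal H\!om}
\newcommand\mhom{\mu hom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Contact transformations of cosphere bundles\\ and the topological type of the base}
\author{Claude}
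\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X_0$ and $X_1$ be closed, connected manifolds of dimension $n\geq 5$ whose
cosphere bundles are contactomorphic. We prove that $X_0$ and $X_1$ are
homeomorphic if the Euler characteristic vanishes, in particular if $n$ is odd,
and the fundamental group is not virtually cyclic. We prove the same for
aspherical manifolds of any Euler characteristic, without assuming the Borel
conjecture. The smooth structure of the cosphere bundle does not suffice for
the first conclusion. The proof quantizes the contact transformation by a
constructible sheaf with integer coefficients, and then uses an antisymmetric
function on $X_0\times X_0$ to construct a null-cobordism of Ranicki's structure
invariant.
\end{abstract}

\section*{Introduction}

Let $X$ be a closed, connected, smooth manifold of dimension $n.$ Its cosphere
bundle $S^*X=(T^*X\setminus 0)/\bbR_+$ has a canonical contact structure. After
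composing with the antipodal map if necessary, a contactomorphism
$S^*X_0\to S^*X_1$ is the same thing as a homogeneous canonical transformation
\begin{equation}
\phi:T^*X_0\setminus 0\longrightarrow T^*X_1\setminus 0.
\end{equation}
These are the maps that underlie elliptic Fourier integral operators and
symplectic conjugacies of geodesic flows. We consider the question whether the
existence of $\phi$ forces $X_0$ and $X_1$ to be the same manifold.

The corresponding question for the full cotangent bundle has been studied
extensively. A closed exact Lagrangian in $T^*X$ is homotopy equivalent to $X,$
see~\cite{FSS,Ab,Kr,Gu}, and the equivalence is simple, see~\cite{AK}.
Restrictions on its normal invariant and smooth structure are obtained
in~\cite{AACK,AG}. To apply these results to a symplectomorphism one uses the
image of the zero section. The map $\phi$ is not defined there, and in general
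no exact Lagrangian is available. For cosphere bundles there are computations of
contact invariants in special cases, such as three dimensional lens spaces,
see~\cite{AMM}. We know of no published theorem that recovers the topological
type of the base for a general class of manifolds in high dimensions.

In this paper we show that $X_0$ and $X_1$ are \emph{homeomorphic}, provided
that $n\geq 5$ and one of the following conditions holds:
\begin{enumerate}
\item[(a)] $\chi(X_0)=0$ and $\pi_1(X_0)$ is not virtually cyclic;
\item[(b)] $X_0$ and $X_1$ are aspherical.
\end{enumerate}
Finite groups count as virtually cyclic. In odd dimensions (a) is only a
condition on the fundamental group. In case (a) we prove, more precisely, that
for every nowhere vanishing one-form $\alpha$ on $X_0$ the composition
\begin{equation}
f:X_0\overset{\alpha}{\longrightarrow}T^*X_0\setminus 0
\overset{\phi}{\longrightarrow}T^*X_1\setminus 0\longrightarrow X_1
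\label{eq.f}
\end{equation}
is homotopic to a homeomorphism. The contact structure is essential here: there
are infinite families of pairwise non-homeomorphic manifolds satisfying (a) whose
cosphere bundles are all diffeomorphic. We do not settle the question for
virtually cyclic groups, nor for non-aspherical manifolds with $\chi\neq 0.$

The proof has three parts. We first construct a sheaf whose microsupport at
infinity is the graph of $\phi.$ As $\phi$ need not be isotopic to the identity,
the quantization theorem of~\cite{GKS} does not provide one. We start from
Guillermou's doubling construction, see~\cite{Gu,NS,KL}, and push one of the two
copies of the graph to infinity with the geodesic flow. Limits of this sort are
used by Tamarkin and Kuo, see~\cite{Ta,Ku}. The obstructions met along the way
vanish for reasons of degree. This is the sheaf theoretic form of the index
positivity of cosphere bundles, familiar from Floer theory, see~\cite{La}.

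The resulting sheaf generally has stalks of infinite rank. The second step is to
remove a locally constant part, leaving a constructible sheaf with compact
support on a suitable covering space. This uses the ends of the fundamental
group. In the last step we form the product of this sheaf with its dual, and cut
it along the zero set of an antisymmetric function. The cutting is modeled on the
use of difference functions to prove duality for generating families,
see~\cite{FR}. It yields an algebraic cobordism to which Ranicki's
classification of topological manifolds applies, see~\cite{Ra}.

Section~\ref{s.back} collects the facts we need from microlocal sheaf theory.
The first sheaf is constructed in Section~\ref{s.kernel}, and the compactly
supported one in Section~\ref{s.compact}. In Section~\ref{s.structure} we give a
criterion for a map to be homotopic to a homeomorphism. The main results,
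Theorems~\ref{thm.a} and~\ref{thm.b}, are proved in Section~\ref{s.main}, which
ends with the examples mentioned above.

\section{Background on microlocal sheaves}\label{s.back}

A \emph{sheaf} is an object of the unbounded derived $\infty$-category of sheaves
of abelian groups. All functors are derived, and $\Hom$ denotes the complex of
morphisms. We use cohomological degrees, with truncations $\tau_{\leq a}$ and
subcategories $D^{\leq a},D^{\geq a}.$ A \emph{local system} is a locally
constant sheaf, with no finiteness condition. A \emph{constructible} sheaf is
$\bbR$-constructible, with perfect stalks. The microsupport of a sheaf $F$ on a
manifold $M$ is denoted $\MS(F),$ and its part at infinity is
$\MS^\infty(F)\subset S^*M.$ We use the microsupport estimates of~\cite{KS};
for the unbounded setting see~\cite{RS,KL}.

We regard $\mhom(F,G)$ as a sheaf on $S^*M.$ If $\pi:S^*M\to M$ is the projection
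and $\delta$ the diagonal embedding, then there is Sato's triangle
\begin{equation}
\delta^*\sHom(\pr_1^*F,\pr_2^*G)\longrightarrow\sHom(F,G)\longrightarrow
\pi_*\mhom(F,G).
\label{eq.sato}
\end{equation}
We also need Tamarkin's estimate for the non-proper projection
$\pr:M\times\bbR\to M,$ see~\cite{Ta,GS}. Let $\theta$ be the variable dual to
$t\in\bbR.$ Then
\begin{equation}
\MS(\pr_!F)\subset\{\lim\zeta_j:\:(\zeta_j;t_j,\theta_j)\in\MS(F)\text{ and }
\theta_j\to 0\}.
\label{eq.tamarkin}
\end{equation}

Let $P_z$ be the local system whose stalk at $z'$ is the complex of chains on the
space of paths from $z$ to $z'.$ The inclusion of local systems into sheaves has
a left adjoint $\iota^*,$ with
$(\iota^*F)_z=\Gamma_c(M;F\otimes P_z\otimes\omega_M).$ We call $F$
\emph{orthogonal} if $\iota^*F=0.$ This is equivalent to $\Hom(F,L)=0$ for all
local systems $L,$ and also to $\Gamma_c(M;F\otimes L)=0$ for all $L.$
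Suppose that $M$ is simply connected, of dimension $n.$ Then the skyscraper sheaf
satisfies $\iota^*\bbZ_z=P_z[n].$ If the top cohomology of a local system $L$ on
$M$ is a group $H$ in degree $a,$ then that of $\Gamma_c(M;L)$ is $H,$ in degree
$a+n.$

Let $\Lambda\subset S^*M$ be a compact, real analytic Legendrian submanifold whose
projection to $M$ has finite fibers. The image of this projection is the
\emph{front}. A \emph{microsheaf} on $\Lambda$ is a section of the
Kashiwara--Schapira stack, whose sheaves of morphisms are given by $\mhom.$ A
sheaf whose microsupport agrees with $\Lambda$ near $\Lambda$ defines a
microsheaf, its \emph{microlocalization}. We use the following facts,
see~\cite[Parts 10 and 11]{Gu} and~\cite{NS,KL}.
\begin{enumerate}
\item For $z\in M,$ microlocalization identifies the category of germs at $z$ of
sheaves with $\MS^\infty\subset\Lambda,$ modulo constant sheaves, with the product
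of the categories of germs of microsheaves at the points of $\Lambda$ over $z.$ A
germ with perfect microstalks receives a map from a constructible germ, with
constant cone.
\item Simple microsheaves, those with microstalk a shift of $\bbZ,$ exist locally.
The obstruction to the existence of a global one is a pair
$(\mu,w)\in H^1(\Lambda;\bbZ)\times H^2(\Lambda;\bbZ/2).$
\end{enumerate}
If $(\mu,w)$ extends to $M,$ then a global simple microsheaf exists in the
corresponding category of \emph{twisted} sheaves. These are locally ordinary
sheaves, glued with shifts prescribed by $\mu$ and signs prescribed by $w.$ The
preceding statements apply to them. Twists add under tensor product and change
sign under duality. Truncations are globally defined when $\mu=0.$

\section{A kernel for the contact transformation}\label{s.kernel}

From now on $n\geq 5.$ The projections $S^*X_i\to X_i$ are $(n-1)$-connected, so
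$\phi$ identifies the fundamental groups of $X_0$ and $X_1.$ We denote this group
by $\Pi$ and the universal covers by $M_0$ and $M_1.$ The map $\phi$ lifts to an
equivariant transformation of the covers, also called $\phi.$ Let
$$N=(M_0\times M_1)/\Pi,$$
with projections $p_i:N\to X_i.$ We write covectors on $N$ as $\zeta=(\xi,\eta).$
The covectors $(-\xi,\phi(\xi))$ define a compact Legendrian
$\Lambda\subset S^*N,$ diffeomorphic to $S^*X_0.$

Fix real analytic structures on $X_0$ and $X_1.$ A small Legendrian perturbation
of $\Lambda$ is again the graph of a homogeneous canonical transformation. The
front projection is finite for an open dense set of Legendrians, and analytic
Legendrians are dense, see~\cite{Gu,CE}. We therefore assume that $\phi$ is
analytic and that $\Lambda\to N$ is finite. This does not change the homotopy
class of~\eqref{eq.f}. The obstruction $(\mu,w)$ is pulled back from $X_0,$ and
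so extends to $N.$ We fix a simple twisted microsheaf $\fm$ on $\Lambda.$ The
twist is removed at the end of the next section.

Choose a smooth bumpy metric on $X_1,$ see~\cite{An}. It has finitely many closed
geodesics below any given length. We call $t>0$ \emph{critical} if it is the
length of a closed geodesic. Let $g_t$ be the homogeneous geodesic flow, and let
$\Lambda_t$ be the graph of $g_t\circ\phi.$ Then $\Lambda_s$ and $\Lambda_t$ are
disjoint unless $|s-t|$ is zero or critical. As $g_t$ preserves length, there is
a $c>0$ such that
\begin{equation}
|\eta|\geq c|\zeta|\quad\text{on the cone over }\Lambda_t,\text{ for all }t.
\label{eq.ratio}
\end{equation}

Let $G=(G_t)_{t\geq 0}$ be the kernel on $X_1\times X_1$ that quantizes $g_t,$
see~\cite{GKS}. We have $G_0=\bbZ_\Delta$ and $G_s\circ G_t=G_{s+t},$ and there
are continuation maps $G_s\to G_t$ for $s\leq t.$ For small $t>0,$ the kernel
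$G_t$ is $\bbZ_{\{\operatorname{dist}<t\}}[n],$ up to an orientation sheaf. These
kernels act on twisted sheaves on $N$ through the second variable. They carry
$\fm$ to a microsheaf $\fm_t$ on $\Lambda_t.$

The next lemma is the doubling construction of~\cite{Gu,NS,KL}. We recall the
argument, as we use it for twisted sheaves and with a time parameter.

\begin{lemma}\label{lem.double}
For small $\epsilon>0$ there is a compactly supported sheaf $\bD$ on
$N\times[0,\epsilon],$ given locally by
\begin{equation}
\bD=\fib(F'\boxtimes\bbZ\longrightarrow F'\circ G),
\label{eq.double}
\end{equation}
where $F'$ is a local representative of $\fm.$ For $0\leq s<s'\leq s+\epsilon$ put
$D_{s,s'}=\bD_{s'-s}\circ G_s.$ This sheaf has
$\MS^\infty=\Lambda_s\cup\Lambda_{s'},$ with microlocalizations $\fm_s$ and
$\fm_{s'}[-1].$ For $s<u<s'$ there are triangles $D_{s,u}\to D_{s,s'}\to D_{u,s'}.$
If $\MS^\infty(F)$ is disjoint from $\Lambda_u$ for all $s<u<s',$ then
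microlocalization along $\Lambda_s$ is an isomorphism
\begin{equation}
\Hom(D_{s,s'},F)\simeq\Gamma(\Lambda_s;\mhom(\fm_s,F)).
\label{eq.hom}
\end{equation}
\end{lemma}
\begin{proof}
The functor of $F'$ in~\eqref{eq.double} annihilates constant sheaves, and its
germ at $(z,0)$ depends only on the germ of $F'$ at $z.$ By the first fact above,
it defines a morphism from the stack of microsheaves, pushed forward to $N,$ to
the stack of germs along $N\times\{0\}$ of sheaves on $N\times[0,\infty).$ The
image of $\fm$ vanishes away from the compact front, so it is defined on
$N\times[0,\epsilon]$ for some $\epsilon.$ The triangles are obtained from their
local versions in the same way. The microlocalizations can be read off
from~\eqref{eq.double}.

Consider the direct image of $\sHom(\bD\circ G_s,F\boxtimes\bbZ)$ on the interval
$(0,s'-s).$ The covectors in $\MS(\bD\circ G_s)$ with $\theta\neq 0$ lie over the
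moving Legendrian $\Lambda_{s+t}$ and have $\theta=-|\eta|.$
By~\eqref{eq.ratio} and the hypothesis on $F,$ the direct image is locally
constant. Hence $\Hom(D_{s,u},F)$ is independent of $u\in(s,s').$ This extends
to $u=s',$ because $D_{s,s'}=\colim_{u<s'}D_{s,u}.$

It remains to let $u$ decrease to $s.$ For a local representative $F'$ of $\fm_s$
we have
$$\colim_{t\downarrow 0}\sHom(F'\circ G_t,F)\simeq
\delta^*\sHom(\pr_1^*F',\pr_2^*F).$$
For the geodesic flow of $N$ itself, this holds because the left side takes
sections over shrinking neighborhoods of the diagonal. Near $\Lambda_s$ our
Hamiltonian $|\eta|$ agrees with a positive Hamiltonian on $S^*N.$ Locally, each
of two positive Hamiltonians is bounded by a multiple of the other, so they give
the same colimit. Now~\eqref{eq.hom} follows from~\eqref{eq.sato}.
\end{proof}

The following estimate allows us to pass the critical times.

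\begin{lemma}\label{lem.degree}
If $s>0,$ then $\mhom(\fm_s,\fm)\in D^{\geq n-1}.$
\end{lemma}
\begin{proof}
A point $\lambda\in\Lambda_s\cap\Lambda$ is fixed by the time $s$ flow. Near
$\lambda,$ the microsheaf $\fm$ is the kernel of a quantized contact
transformation. Composition with this kernel carries $\bbZ_\Delta$ to $\fm$ and
$G_s$ to $\fm_s,$ and it preserves $\mhom,$ see Theorem 7.2.1 and Corollary 7.2.2
in~\cite{KS}. It therefore suffices to bound the stalks of
$\mhom(G_s,\bbZ_\Delta)$ on $S^*(X_1\times X_1).$

Write $G_s$ as the $m$-fold composition of $G_{s/m},$ for a large $m.$ Each stalk
is then the compactly supported cohomology of an open subset of $X_1^{m-1},$ with
rank one coefficients, shifted by $mn.$ Thus $G_s\in D^{\leq -n}.$ The first two
terms of~\eqref{eq.sato}, for the pair $(G_s,\bbZ_\Delta),$ lie in $D^{\geq n},$
and so the third lies in $D^{\geq n-1}.$ The support of $\mhom(G_s,\bbZ_\Delta)$
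is contained in finitely many circles, which project to closed geodesics in the
diagonal. The projection $\pi$ is finite on this set. Hence each stalk of $\mhom$
is a summand of a stalk of $\pi_*\mhom.$
\end{proof}

\begin{proposition}\label{prop.E}
There is an orthogonal twisted sheaf $E$ on $N$ with $\MS^\infty(E)=\Lambda$ and
microlocalization $\fm.$ If $F$ is any twisted sheaf with $\MS^\infty(F)=\Lambda$
and microlocalization $\fm,$ then there is a morphism $E\to F$ inducing the
identity of $\fm.$
\end{proposition}
\begin{proof}
Take $\epsilon$ smaller than every critical time, and such that no integer
multiple of it is critical. Put $D_k=D_{k\epsilon,(k+1)\epsilon}.$ We construct
sheaves $F_k,$ for $k\geq 1,$ with
$\MS^\infty(F_k)=\Lambda\cup\Lambda_{k\epsilon}$ and microlocalizations $\fm$ and
$\fm_{k\epsilon}[-1].$ Let $F_1=D_0.$ Given $F_k,$ subdivide
$[k\epsilon,(k+1)\epsilon]$ at the critical times. By Lemma~\ref{lem.double}, the
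fiber of the microlocalization map
$$\Hom(D_k,F_k[1])\longrightarrow\Gamma(\Lambda_{k\epsilon};\bbZ)$$
is a finite extension of complexes $\Gamma(\mhom(\fm_s,\fm))[1],$ with $s$
critical. By Lemma~\ref{lem.degree} it lies in $D^{\geq n-2}.$ Hence the section
$1$ lifts to a morphism $D_k\to F_k[1].$ Let $F_{k+1}$ be its fiber. The
microsupport along $\Lambda_{k\epsilon}$ cancels, and we have triangles
$$F_k\longrightarrow F_{k+1}\longrightarrow D_k.$$
We set $E=\colim F_k.$

To estimate $\MS(E),$ let $\bF_k$ be the fiber of the composite map
$$\bD\circ G_{k\epsilon}\longrightarrow D_k\boxtimes\bbZ\longrightarrow
F_k[1]\boxtimes\bbZ\quad\text{ on }N\times(0,\epsilon).$$
The stationary microsupport over $\Lambda_{k\epsilon}$ cancels here too. Thus a
point $(\zeta;t,\theta)$ of $\MS(\bF_k),$ with $\zeta\neq 0,$ either has $\zeta$
over $\Lambda$ and $\theta=0,$ or has $\zeta$ over $\Lambda_{k\epsilon+t}$ and
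$\theta=-|\eta|.$ The map $F_k\to F_{k+1}$ factors through the slices
$(\bF_k)_t,$ compatibly with continuation. Restrict each $\bF_k$ to the interval
$(\epsilon/3,2\epsilon/3],$ place these intervals end to end, and glue by the maps
$$(\bF_k)_{2\epsilon/3}\longrightarrow F_{k+1}\longrightarrow
(\bF_{k+1})_{\epsilon/3}.$$
After extending by zero to the left, we obtain a sheaf $\bF$ on $N\times\bbR$ with
$\pr_!\bF[1]=E.$ The microsupport of $\bbZ_{(a,b]}$ lies in $\{\theta\leq 0\},$ so
the cuts can only decrease $\theta.$ By~\eqref{eq.ratio}, every point of
$\MS(\bF)$ with $\zeta$ nonzero and not over $\Lambda$ satisfies
$\theta\leq -c|\zeta|.$ The estimate~\eqref{eq.tamarkin} now gives
$\MS^\infty(E)\subset\Lambda.$

The same argument, applied to the cones of the maps $D_0\boxtimes\bbZ\to\bF_k,$
shows that $\cone(D_0\to E)$ has $\MS^\infty\subset\Lambda_\epsilon.$ This set is
disjoint from $\Lambda,$ so the microlocalization of $E$ is $\fm.$

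Finally, $\Hom(E,F)=\lim\Hom(F_k,F).$ If $F$ is a local system, then this vanishes
by~\eqref{eq.hom}. If $F$ is as in the statement, then the two lemmas give
$\Hom(D_0,F)=\Gamma(\Lambda;\bbZ),$ and $\Hom(D_k,F)\in D^{\geq n-1}$ for
$k\geq 1.$ The fiber of $\Hom(E,F)\to\Gamma(\Lambda;\bbZ)$ therefore lies in
$D^{\geq n-1},$ and the section $1$ lifts.
\end{proof}

\section{A kernel with compact support}\label{s.compact}

In this section we assume that $\Pi$ is not virtually cyclic. It then has either
one end or infinitely many, and so does $M_1.$

We use the same letter for a sheaf $F$ on $N$ and for its pullback to
$M_0\times M_1,$ where we fix orientations and a trivialization of $\mu.$ The
slices of the pullback are denoted $F_x,$ on $M_1,$ and $F^y,$ on $M_0.$ Suppose
that $\MS^\infty(F)\subset\pm\Lambda.$ Over a relatively compact subset of either
factor, $F$ is locally constant outside a compact subset of the other factor. We
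can cut off by a large smooth domain in the fiber, at the cost of a locally
constant term. The microsupport estimate for proper direct images therefore
applies to the projections used below.

For example, if $L$ is a local system on $M_1,$ then $\pr_{M_0!}(E\otimes L)$ is a
local system, because neither component of a covector over $\Lambda$ vanishes. It
is orthogonal, since $E$ is, and hence it is zero. The same is true with the
factors exchanged. Thus \emph{all slices of $E$ are orthogonal.} They are also
bounded above. Indeed, $\tau_{>m}E^y$ is a local system for large $m,$ so the map
$E^y\to\tau_{>m}E^y$ is zero.

We define the dual of a sheaf on $N$ by
$$F^\vee=\sHom(F,p_0^*\omega_{X_0}).$$
The antipodal Legendrian $-\Lambda$ is the graph of $\xi\mapsto-\phi(-\xi),$ and
it carries the dual microsheaf $\fm^\vee.$ Let $E'$ be the sheaf given by
Proposition~\ref{prop.E} for these data. Then $(E')^\vee$ has microlocalization
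$\fm.$ The proposition gives a triangle
\begin{equation}
R\longrightarrow E\longrightarrow (E')^\vee,
\label{eq.R}
\end{equation}
in which $R$ is a twisted local system on $N.$

\begin{lemma}\label{lem.comp}
Let $F$ and $F'$ be sheaves on $N$ with microsupports at infinity $\Lambda$ and
$-\Lambda,$ and with microlocalizations $\fm$ and $\fm^\vee.$ Let
$F\to(F')^\vee$ induce the identity of $\fm.$ Define sheaves $C_i$ on
$M_i\times M_i$ by composing these kernels, so that
$$C_0(x,x')=\Gamma_c(M_1;F_x\otimes F'_{x'}),\qquad
C_1(y,y')=\Gamma_c(M_0;F^y\otimes F^{\prime y'}).$$
Then the maps $C_i\to\bbZ_\Delta,$ obtained by integrating the pairing, have
locally constant cones.
\end{lemma}
\begin{proof}
The two factors of the sheaf $F_{13}\otimes F'_{23}$ on $M_0\times M_0\times M_1$
are non-characteristic for each other. Hence
\begin{equation}
\MS(F_{13}\otimes F'_{23})\subset\{(-\xi,\xi',\phi(\xi)-\phi(\xi'))\}.
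\label{eq.ssP}
\end{equation}
Here $\phi(\xi)$ and $\phi(\xi')$ are based at the same point, and $\phi(0)$ stands
for the zero covector at any point. As $\phi$ is injective, the last component
vanishes only if $\xi=\xi',$ or if both are zero. Therefore
$\MS^\infty(C_0)$ is contained in the conormal bundle of $\Delta,$ and exactly one
covector upstairs contributes to each nonzero $(-\xi,\xi).$

It follows that the microlocal germ of $C_0$ at $(-\xi,\xi)$ is the microlocal
composition of the germs of $F$ and $F',$ see Sections 6.1 and 7.3
of~\cite{KS}. By the first fact in Section~\ref{s.back}, we may replace these
germs by constructible ones. For a constructible simple kernel along the graph
of a contact transformation, the pairing with the dual kernel is a microlocal
isomorphism onto $\bbZ_\Delta.$ This is the statement on kernels that is proved in
Theorem 7.2.1 of~\cite{KS}. The cone of $C_0\to\bbZ_\Delta$ thus has no nonzero
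microsupport. The proof for $C_1$ is the same.
\end{proof}

Let $\gamma:[0,\infty)\to M_1$ be a proper ray, starting at $y.$ Pull $E$ back to
$M_0\times[0,\infty).$ Let $H$ and $S$ be its direct images on $M_0,$ with and
without proper supports, and put
$$L_\gamma=\cone(H\longrightarrow S).$$
On a relatively compact open set, $L_\gamma$ agrees with $E^{\gamma(s)}$ for all
large $s.$ It is therefore a twisted local system, bounded above. Up to
isomorphism, its stalk depends only on the end of $M_1$ defined by $\gamma.$ Let
$\hat\gamma$ be the closed set of $x\in M_0$ for which some $(x,\gamma(s))$ lies
on the front. Off $\hat\gamma$ we have $H=0,$ and
\begin{equation}
E^y\simeq S\simeq L_\gamma\quad\text{ on }M_0\setminus\hat\gamma.
\label{eq.off}
\end{equation}
We define $L'_\gamma$ in the same way, using $E'.$

The fronts of the Legendrian spheres $\phi(S^*_xM_0)$ have uniformly bounded
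diameter. Call two rays \emph{distant} if the distance between them exceeds this
bound. In that case $\hat\gamma\cap\hat\gamma'=\emptyset.$

\begin{lemma}\label{lem.rays}
If $\gamma$ and $\gamma'$ are distant, then the top cohomology of
$\Gamma_c(M_0;L_\gamma\otimes L'_{\gamma'})$ is $\bbZ,$ in degree $2-n.$
\end{lemma}
\begin{proof}
Let $y,y'$ be the initial points. Write $L=L_\gamma,$ $L'=L'_{\gamma'}$ and
$\langle A,A'\rangle=\Gamma_c(M_0;A\otimes A').$ Apply Lemma~\ref{lem.comp} to $E$
and $E'.$ The sheaf $C_1(\cdot,y')$ on $M_1$ is orthogonal, because the slices
$E_x$ are. The locally constant cone of $C_1(\cdot,y')\to\bbZ_{y'}$ is therefore
$\iota^*\bbZ_{y'}=P_{y'}[n].$ As $y\neq y',$ we obtain
\begin{equation}
\langle E^y,E^{\prime y'}\rangle\simeq C_*(\Omega M_1)[n-1].
\label{eq.loops}
\end{equation}

Let $J=\fib(S\to E^y).$ Both $H$ and $J$ are supported in $\hat\gamma,$ and near
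this set $E^{\prime y'}\simeq L',$ by~\eqref{eq.off}. The sheaf $H$ is orthogonal,
as all the slices $E^{\gamma(s)}$ are. Hence
$$\langle H,E^{\prime y'}\rangle=\langle H,L'\rangle=0.$$
We also have $\langle L,E^{\prime y'}\rangle=0,$ and so
$\langle S,E^{\prime y'}\rangle=0.$ Using, in addition, that
$\langle E^y,L'\rangle=0,$ we find
$$\langle E^y,E^{\prime y'}\rangle[-1]\simeq\langle J,E^{\prime y'}\rangle\simeq
\langle J,L'\rangle\simeq\langle S,L'\rangle\simeq\langle L,L'\rangle.$$
The lemma follows from~\eqref{eq.loops}, since $\Omega M_1$ is connected.
\end{proof}

\begin{proposition}\label{prop.K}
Suppose that $\Pi$ is not virtually cyclic. There is an untwisted, compactly
supported, constructible sheaf $K$ on $N,$ with $\MS^\infty(K)=\Lambda,$ such that
\begin{enumerate}
\item for the pair $(K,K^\vee),$ the map $C_0\to\bbZ_\Delta$ is an isomorphism;
\item $p_{1!}K$ is a local system whose stalk is a shift of $\bbZ.$
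\end{enumerate}
\end{proposition}
\begin{proof}
We begin by bounding the degrees of the stalks of $E$ and $E'$ at infinity. Let
$\gamma,\gamma'$ be distant rays. By Lemma~\ref{lem.rays}, the twisted local
system $L_\gamma\otimes\bbQ$ on $M_0$ is nonzero. This forces $w$ to vanish on
$\pi_2(M_0),$ so the twist is trivial on $M_0.$

For a prime field $k,$ let $a_k$ and $a_k'$ be the top degrees of
$L_\gamma\otimes k$ and $L'_{\gamma'}\otimes k.$ The lemma gives
\begin{equation}
a_k+a_k'=2-2n.
\label{eq.sum}
\end{equation}
Put $a=a_\bbQ$ and $a'=a'_\bbQ.$ The map from the costalk at a point $x$ to
compactly supported cohomology defines a pairing
$$H^a(L_\gamma)_x\otimes H^{a'}(L'_{\gamma'})_x\longrightarrow
H_c^{2-n}(M_0;L_\gamma\otimes L'_{\gamma'})=\bbZ,$$
which is rationally an isomorphism. Each factor on the left thus has a nonzero
homomorphism to $\bbZ,$ and so has $\bbZ$ as a direct summand. Hence $a_k\geq a$
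and $a'_k\geq a'$ for every $k,$ and~\eqref{eq.sum} forces equality. For
$j\geq a+2,$ the group $H^j(L_\gamma)_x$ is torsion. Its elements of order $p$
form a quotient of $H^{j-1}(L_\gamma\otimes\bbF_p)_x=0.$ The same reasoning applies
to $L'_{\gamma'},$ and therefore
\begin{equation}
L_\gamma\in D^{\leq a+1},\qquad L'_{\gamma'}\in D^{\leq a'+1}.
\label{eq.bounds}
\end{equation}

The integers $a$ and $a'$ depend only on the ends of $\gamma$ and $\gamma',$
respectively. If $M_1$ has one end, then two tails of a geodesic line are distant
rays. Otherwise there are at least three ends, and rays to distinct ends have
distant tails. The relation $a(e)+a'(e')=2-2n,$ for all ends $e\neq e',$ then
implies that $a$ and $a'$ are constant. In either case~\eqref{eq.bounds} holds
for all rays, with fixed $a$ and $a'.$ A deck transformation $g$ shifts the
stalks of $E$ by $\mu(g).$ Since $a$ is constant, it follows that $\mu=0.$

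We may now truncate on $N,$ and we define
\begin{equation}
K=\cone(\tau_{\leq a+1}R\longrightarrow E).
\end{equation}
Let $x$ range over a compact connected subset of $M_0$ that maps onto $X_0.$ If
$y$ lies outside a sufficiently large compact set, then the stalks of $E$ and $E'$
at $(x,y)$ are those attached to some end. The stalk of $E$ thus lies in
$D^{\leq a+1}.$ The stalk of $(E')^\vee$ is $\Hom(E'_{(x,y)},\bbZ)[n],$ whose
cohomology lies in degrees at least
$$-(a'+1)-n=a+n-3\geq a+2.$$
It follows from~\eqref{eq.R} that $K_{(x,y)}=0.$ So $K$ has compact support in
$N.$ Its microlocalization is $\fm,$ and hence any two of its stalks differ by
perfect complexes. As $N$ is connected and noncompact, some stalk vanishes, and
$K$ is constructible.

Apply Lemma~\ref{lem.comp} to $K$ and $K^\vee.$ Now $C_0$ and $C_1$ vanish far from
the diagonals, so the locally constant cones are zero. This gives the first
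assertion. Let $U=p_{0!}K,$ a twisted local system on $X_0$ with perfect stalks.
Integrating the isomorphism $C_1(\cdot,y')\simeq\bbZ_{y'}$ over $M_1$ gives
$$\Gamma_c(M_0;U\otimes (K^\vee)^{y'})\simeq\bbZ.$$
As $M_0$ is simply connected, over each prime field $k$ there is a spectral
sequence
$$H_c^i(M_0;(K^\vee)^{y'}\otimes k)\otimes H^j(U_x\otimes k)\Longrightarrow k.$$
As in~\cite{FSS}, we observe that the terms of lowest and highest total degree
both survive. Hence both factors have total dimension one. A perfect complex of
abelian groups with this property for all $k$ is a shift of $\bbZ.$ This applies
to $U_x$ and to $\Gamma_c(M_0;(K^\vee)^{y'}),$ and so also to the dual complex
$\Gamma_c(M_0;K^{y'}).$

In particular $U$ is invertible. The sheaf $K\otimes p_0^*U^{-1}$ is untwisted,
and has all the stated properties.
\end{proof}

\section{The structure invariant}\label{s.structure}

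Let $X$ be a closed, connected, analytic $n$-manifold with fundamental group
$\Pi.$ Constructible sheaves on $X$ have the duality $F\mapsto\sHom(F,\bbZ).$ A
\emph{symmetric form} on $F$ is a point of $\Hom(F\otimes F,\bbZ)^{hC_2},$ and a
\emph{quadratic form} is a point of the homotopy orbits. A form is
\emph{Poincar\'e} if it identifies $F$ with its dual. For a fixed triangulation,
Poincar\'e objects are Ranicki's $n$-dimensional locally Poincar\'e complexes over
$X,$ twisted by the orientation character. For the description in terms of
sheaves see~\cite{Wo,Lu}. A \emph{cobordism} between Poincar\'e objects is a
diagram $F\leftarrow W\to F',$ with a homotopy between the two forms induced on
$W,$ which satisfies Lefschetz duality. If $f:X'\to X$ is an analytic map of closed
$n$-manifolds, then a trivialization of the relative orientation sheaf $f^!\bbZ$
makes $f_*\bbZ$ a symmetric Poincar\'e object.

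Let $\cA$ be the category of constructible sheaves $F$ for which the simplicial
cochain complex $C^*(X;F\otimes\bbZ\Pi)$ is acyclic and has zero Whitehead torsion.
It is closed under cones and duality. If $F\in\cA,$ then $\iota^*F$ is bounded
above and has no compactly supported cohomology on the universal cover. Hence
$\iota^*F=0.$ In particular,
\begin{equation}
\Hom(F,\bbZ)=\Hom(\bbZ,F)=0\quad\text{ for }F\in\cA.
\label{eq.orth}
\end{equation}

We use the following form of Ranicki's theorem, see Sections 18 and 25, and
Appendices A and C, of~\cite{Ra}. Suppose that $n\geq 5$ and that $f:X'\to X$ is a
simple homotopy equivalence. The orthogonal complement of the unit
$\bbZ\to f_*\bbZ$ lies in $\cA,$ and its symmetric form has a quadratic
refinement. The cobordism class of this quadratic Poincar\'e object in $\cA$ is
the \emph{structure invariant} of $f.$ It vanishes if and only if $f$ is homotopic
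to a homeomorphism. No connectivity is required of the cobordism, because the
connective structure group of an $n$-manifold injects into the periodic one.

\begin{lemma}\label{lem.criterion}
Let $f:X'\to X$ be an analytic map of closed, connected manifolds of dimension
$n\geq 5,$ which induces an isomorphism of fundamental groups. Fix a
trivialization of $f^!\bbZ,$ and give $\bbZ$ one of the forms $\pm 1.$ Suppose that
there is a symmetric cobordism
$$\bbZ\longleftarrow W\longrightarrow f_*\bbZ$$
in which the fibers of both maps lie in $\cA.$ Then $f$ is homotopic to a
homeomorphism.
\end{lemma}
\begin{proof}
By~\eqref{eq.orth}, both $W$ and $f_*\bbZ$ split canonically as the sum of $\bbZ$
and an object of $\cA.$ The maps respect these splittings, and the splittings are
orthogonal for every form. The summand $\bbZ\to f_*\bbZ$ generates $H^0(X';\bbZ),$
so it is the unit, up to sign. Its complement $Q$ lies in $\cA,$ which says that
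$f$ is a simple homotopy equivalence. The part of the cobordism lying in $\cA$ is
a symmetric null-cobordism of $Q.$

It remains to see that symmetric and quadratic forms coincide on $\cA.$ This is
the basic fact of Weiss's visible theory, see~\cite{We,Ra}. The cofiber of the map
from quadratic to symmetric forms is the Tate construction
$$T(F)=\Hom(F\otimes F,\bbZ)^{tC_2},$$
which is an exact functor of $F.$ Fix a triangulation. The sheaves constructible
for it are the perfect modules over the poset of faces, with generators the
constant sheaves $\bbZ_\sigma$ on closed simplices. The restriction maps
$\bbZ_\sigma\to\bbZ_{\sigma'}$ to faces induce isomorphisms on
$\Hom(\,\cdot\,,\bbZ),$ and hence on $T.$ So $T$ factors through the category
obtained by inverting these maps. This is the category of perfect modules over
the chains on $\Omega X,$ and the quotient functor is $\iota^*.$ Therefore $T$
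vanishes on $\cA.$ The null-cobordism of $Q$ thus refines to a quadratic one, and
the structure invariant is zero.
\end{proof}

\section{Antisymmetric functions and the homeomorphism theorems}\label{s.main}

We now construct the cobordism required by Lemma~\ref{lem.criterion}, with
$X=X_1.$ Let $K$ be the sheaf of Proposition~\ref{prop.K}. Put
$$Y=(M_0\times M_0\times M_1)/\Pi=N\times_{X_1}N,\qquad B=(M_0\times M_0)/\Pi,$$
with projections $p:Y\to X_1$ and $r:Y\to B.$ Let $\kappa$ be the involution of
either space that exchanges the two copies of $M_0.$ The diagonal
$\Delta\subset B$ is a copy of $X_0,$ and $r^{-1}(\Delta)=N.$

The sheaf
$$\cP=K_{13}\otimes K^\vee_{23}$$
on $Y$ is constructible and has compact support. The tensor square of the
evaluation map $K\otimes K^\vee\to p_0^*\omega_{X_0}$ is a $C_2$-equivariant
pairing
\begin{equation}
\cP\otimes\kappa^*\cP\longrightarrow\omega_{X_0}\boxtimes\omega_{X_0}=p^!\bbZ.
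\label{eq.form}
\end{equation}
It is nondegenerate, because the two factors of $\cP$ are non-characteristic for
each other, see Proposition 5.4.14 in~\cite{KS}. Thus $\cP$ is a symmetric
Poincar\'e object for the duality $\kappa^*\sHom(\,\cdot\,,p^!\bbZ).$ As
$p\circ\kappa=p,$ the functor $p_!$ carries compactly supported Poincar\'e objects
and cobordisms for this duality to Poincar\'e objects and cobordisms on $X_1.$
Proposition~\ref{prop.K} gives
\begin{equation}
p_!\cP=p_{1!}K\otimes p_{1!}K^\vee\simeq\bbZ,\qquad r_!\cP\simeq\ell_\Delta.
\label{eq.push}
\end{equation}
Here $\ell$ is the rank one local system on $\Delta$ defined by the product of the
orientation characters of $X_0$ and $X_1.$

\begin{lemma}\label{lem.acyclic}
If $F$ is a compactly supported, constructible sheaf on $Y$ with $r_!F=0,$ then
$p_!F\in\cA.$
\end{lemma}
\begin{proof}
Triangulate $B.$ Then $F$ is a finite extension of its restrictions over open
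simplices $\sigma,$ extended by zero, and each of these has $\Gamma_c=0.$ We have
$r^{-1}(\bar\sigma)=\bar\sigma\times M_1,$ and on this set $p$ factors through
$M_1.$ The corresponding piece of $p_!F$ is therefore the direct image of a
compactly supported, constructible sheaf on $M_1$ with $\Gamma_c=0.$ Its cochain
complex with coefficients in $\bbZ\Pi$ is induced from a finite acyclic complex
over $\bbZ.$ Such a complex has zero Whitehead torsion.
\end{proof}

Let $h$ be an analytic function on $B$ with $h\circ\kappa=-h.$ We also regard it
as a function on $Y,$ and we form the sheaf of vanishing cycles
$$\cH=(\Gamma_{\{h\geq 0\}}\cP)_{\{h=0\}}.$$

\begin{lemma}\label{lem.cut}
The sheaf $\cH$ has a symmetric Poincar\'e form, and the following hold.
\begin{enumerate}
\item There is a cobordism $\bbZ\leftarrow W\to p_!\cH$ on $X_1$ in which the
fibers of both maps lie in $\cA.$
\item $r_!\cH\simeq\ell_\Delta.$
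\item Suppose that $(x,x',y)$ lies in the support of $\cH$ and that
$dh(x,x')\neq 0.$ Then $x=x',$ and, writing $dh(x,x)=(-\xi,\xi),$ the point $y$ is
the base point of $\phi(\xi).$
\end{enumerate}
\end{lemma}
\begin{proof}
The involution $\kappa$ exchanges $\{h>0\}$ and $\{h<0\}.$ Hence
$\cP_{\{h>0\}}\otimes\kappa^*\cP_{\{h>0\}}=0,$ and the map $\cP_{\{h>0\}}\to\cP$ is
canonically isotropic for~\eqref{eq.form}. Its dual is the restriction map
$\cP\to\Gamma_{\{h<0\}}\cP,$ so its orthogonal complement is
$\Gamma_{\{h\geq 0\}}\cP.$ The cone of $\cP_{\{h>0\}}\to\Gamma_{\{h\geq 0\}}\cP$ is
$\cH.$ In other words, $\cH$ is obtained from $\cP$ by algebraic surgery. The
trace of the surgery is a cobordism
\begin{equation}
\cP\longleftarrow\Gamma_{\{h\geq 0\}}\cP\longrightarrow\cH,
\label{eq.trace}
\end{equation}
whose maps have fibers $(\Gamma_{\{h<0\}}\cP)[-1]$ and $\cP_{\{h>0\}}.$

The function $h$ is pulled back from $B,$ and $r$ is proper on the support of
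$\cP.$ So all these operations commute with $r_!.$ By~\eqref{eq.push}, the sheaf
$r_!\cP$ is supported in $\Delta\subset\{h=0\}.$ Therefore $r_!$ annihilates both
fibers, which proves (2). Applying $p_!$ to~\eqref{eq.trace}, and using
Lemma~\ref{lem.acyclic}, gives (1).

On the support of $\cH$ we have $dh\in\MS(\cP).$ The component of $dh$ along $M_1$
is zero. Assertion (3) now follows from~\eqref{eq.ssP} and the injectivity of
$\phi.$
\end{proof}

\begin{theorem}\label{thm.a}
Let $X_0$ and $X_1$ be closed, connected manifolds of dimension $n\geq 5,$ and let
$\phi:T^*X_0\setminus 0\to T^*X_1\setminus 0$ be a homogeneous canonical
transformation. Suppose that $\chi(X_0)=0$ and that $\pi_1(X_0)$ is not virtually
cyclic. Then $X_0$ and $X_1$ are homeomorphic. For every nowhere vanishing
one-form $\alpha$ on $X_0,$ the map $f$ in~\eqref{eq.f} is homotopic to a
homeomorphism.
\end{theorem}
\begin{proof}
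A form $\alpha$ exists because $\chi(X_0)=0.$ Choose a smooth antisymmetric
function $h$ on $X_0\times X_0$ with $dh=(-\alpha,\alpha)$ along the diagonal. The
involution is free off the diagonal. By transversality, we can therefore perturb
$h$ there so that $0$ is a regular value. We then approximate $h$ by an analytic
function and take its antisymmetric part. Zero remains a regular value, and
$\alpha$ is replaced by a nearby analytic form. The map $f$ is now analytic, and
it induces the given identification of fundamental groups.

Pull $h$ back to $B.$ By Lemma~\ref{lem.cut}(3), the sheaf $\cH$ is supported on
the lift $\Sigma\subset N$ of the graph of $f.$ The projection $r$ maps $\Sigma$
isomorphically onto $\Delta,$ so part (2) of the lemma gives $\cH\simeq\ell$ on
$\Sigma\simeq X_0.$ The involution fixes $\Sigma$ pointwise, and $p$ restricts to
$f$ there. The form on $\cH$ is thus a symmetric, nondegenerate pairing
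$$\ell\otimes\ell\longrightarrow f^!\bbZ=\ell.$$
This shows that $\ell$ is trivial. All these sheaves lie in degree zero, so the
space of such pairings is discrete, and the form is the one defined by a
trivialization of $f^!\bbZ.$ Hence $p_!\cH$ is $f_*\bbZ,$ with its Poincar\'e
duality form. The theorem follows from Lemmas~\ref{lem.cut}(1)
and~\ref{lem.criterion}.
\end{proof}

If $\chi(X_0)\neq 0,$ then $h$ must have critical points on the diagonal, and we
lose control of the support of $\cH$ over them. For aspherical manifolds no such
control is needed.

\begin{theorem}\label{thm.b}
Let $X_0$ and $X_1$ be closed aspherical manifolds of dimension $n\geq 5$ with
contactomorphic cosphere bundles. Then the resulting isomorphism of fundamental
groups is induced by a homeomorphism $X_0\to X_1.$
\end{theorem}
\begin{proof}
The group $\Pi$ is torsion free and has cohomological dimension $n,$ so it is not
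virtually cyclic. Let $f:X_0\to X_1$ be an analytic map inducing the given
isomorphism. If $\kappa$ fixes the point of $B$ represented by $(x,x'),$ then some
$g\in\Pi$ exchanges $x$ and $x'.$ Then $g^2=1,$ and so $g=1.$ Thus $\kappa$ acts
freely on $B\setminus\Delta.$

Choose a one-form $\alpha$ with nondegenerate zeros, and an antisymmetric function
$h$ on $B$ with $dh=(-\alpha,\alpha)$ along $\Delta.$ Near $\Delta$ the critical
points of $h$ are the zeros of $\alpha,$ and they are nondegenerate. As before, we
can arrange that $h$ is analytic, and that $0$ is a regular value off $\Delta$ on
a neighborhood of the image in $B$ of the support of $\cP.$ By
Lemma~\ref{lem.cut}, the sheaf $\cH$ is then supported in $N,$ on which $\kappa$
is the identity. So $\cH$ is a compactly supported symmetric Poincar\'e object on
$N,$ with values in $p_1^!\bbZ,$ and $p_{0!}\cH\simeq\ell.$

The maps $p_1$ and $f\circ p_0$ from $N$ to $X_1$ agree on fundamental groups. As
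$X_1$ is aspherical, they are joined by a homotopy, which we take to be
subanalytic. The direct image of $\cH\boxtimes\bbZ_{[0,1]}$ under the homotopy is
a cobordism from $p_{1!}\cH$ to $f_*\ell.$ The fibers of its two maps are direct
images of sheaves $\cH\boxtimes\bbZ_I,$ with $I$ a half open interval. The cochain
complex of such a product, with coefficients in $\bbZ\Pi,$ is a shifted cone of an
identity map. Hence these fibers lie in $\cA.$ As in the previous proof, the form
on $p_{0!}\cH$ shows that $\ell$ is trivial, and that $f_*\ell=f_*\bbZ$ carries its
Poincar\'e duality form. We compose this cobordism with the one in
Lemma~\ref{lem.cut}(1), and apply Lemma~\ref{lem.criterion}.
\end{proof}

Theorem~\ref{thm.a} detects differences that are invisible in the smooth topology
of the cosphere bundle.

\begin{corollary}
For each $k\geq 1$ there are infinitely many closed smooth manifolds of dimension
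$4k+3$ that are all simple homotopy equivalent, and whose cosphere bundles are all
diffeomorphic but pairwise non-contactomorphic.
\end{corollary}
\begin{proof}
Let $n=4k+3$ and $X=\bbR P^3\times T^{4k}.$ This manifold is parallelizable. Its
fundamental group has torsion and is not virtually cyclic. By the theorem of Chang
and Weinberger, see~\cite{CW}, the action of the Wall group $L^s_{n+1}$ on $X$
produces infinitely many pairwise non-homeomorphic smooth manifolds $X_j.$ Each
comes with a simple homotopy equivalence to $X$ that is normally cobordant to the
identity.

In particular $X_j$ is stably parallelizable and has the same Kervaire
semicharacteristic as $X.$ It is therefore parallelizable, and
$S^*X_j\simeq X_j\times S^{n-1}.$ By the $\pi$--$\pi$ theorem and the
$s$-cobordism theorem, see~\cite{Wa}, $X_j\times D^n$ is diffeomorphic to
$X\times D^n.$ So the boundaries $S^*X_j$ are all diffeomorphic. By
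Theorem~\ref{thm.a}, no two of them are contactomorphic.
\end{proof}

\begin{remark}
The hypothesis on the fundamental group enters only in
Proposition~\ref{prop.K}. If $\Pi$ is finite, then there are no proper rays. If it
has two ends, then~\eqref{eq.sum} does not force the top degrees at the two ends
to agree. The conclusion of Theorem~\ref{thm.a} holds for any $\phi$ that has a
kernel as in that proposition. We do not know whether the hypothesis on $\Pi,$ or
the one on $\chi,$ can be removed.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ab} M. Abouzaid, \emph{Nearby Lagrangians with vanishing Maslov class},
Invent. Math. 189 (2012).

\bibitem{AACK} M. Abouzaid, D. \'Alvarez-Gavela, S. Courte and T. Kragh,
\emph{Normal invariant of nearby Lagrangians via twisted derivative}, preprint.

\bibitem{AK} M. Abouzaid and T. Kragh, \emph{Simple homotopy equivalence of nearby
Lagrangians}, Acta Math. 220 (2018).

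\bibitem{AMM} M. Abreu, L. Macarini and M. Moreira, \emph{On contact invariants of
non-simply connected Gorenstein toric contact manifolds}, arXiv:1812.10361.

\bibitem{AG} D. \'Alvarez-Gavela, \emph{Framed bordism of Lagrangian homotopy
spheres via generating functions}, arXiv:2606.02409.

\bibitem{An} D. V. Anosov, \emph{On generic properties of closed geodesics},
Math. USSR Izv. 21 (1983).

\bibitem{CW} S. Chang and S. Weinberger, \emph{On invariants of Hirzebruch and
Cheeger--Gromov}, Geom. Topol. 7 (2003).

\bibitem{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and
Back}, AMS Colloquium Publications 59, 2012.

\bibitem{FR} D. Fuchs and D. Rutherford, \emph{Generating families and Legendrian
contact homology in the standard contact space}, J. Topol. 4 (2011).

\bibitem{FSS} K. Fukaya, P. Seidel and I. Smith, \emph{Exact Lagrangian
submanifolds in simply-connected cotangent bundles}, Invent. Math. 172 (2008).

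\bibitem{Gu} S. Guillermou, \emph{Sheaves and symplectic geometry of cotangent
bundles}, Ast\'erisque 440 (2023).

\bibitem{GKS} S. Guillermou, M. Kashiwara and P. Schapira, \emph{Sheaf
quantization of Hamiltonian isotopies and applications to nondisplaceability
problems}, Duke Math. J. 161 (2012).

\bibitem{GS} S. Guillermou and P. Schapira, \emph{Microlocal theory of sheaves and
Tamarkin's non displaceability theorem}, in Homological Mirror Symmetry and
Tropical Geometry, Springer, 2014.

\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on Manifolds},
Grundlehren 292, Springer, 1990.

\bibitem{Kr} T. Kragh, \emph{Parametrized ring-spectra and the nearby Lagrangian
conjecture}, with an appendix by M. Abouzaid, Geom. Topol. 17 (2013).

\bibitem{Ku} C. Kuo, \emph{Wrapped sheaves}, Adv. Math. 415 (2023).

\bibitem{KL} C. Kuo and W. Li, \emph{Spherical adjunction and Serre functor from
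microlocalization}, arXiv:2210.06643.

\bibitem{La} O. Lazarev, \emph{Contact manifolds with flexible fillings},
Geom. Funct. Anal. 30 (2020).

\bibitem{Lu} J. Lurie, \emph{Algebraic L-theory and surgery}, lecture notes,
Harvard University, 2011.

\bibitem{NS} D. Nadler and V. Shende, \emph{Sheaf quantization in Weinstein
symplectic manifolds}, arXiv:2007.10154.

\bibitem{Ra} A. Ranicki, \emph{Algebraic L-theory and Topological Manifolds},
Cambridge Tracts in Mathematics 102, 1992.

\bibitem{RS} M. Robalo and P. Schapira, \emph{A lemma for microlocal sheaf theory
in the $\infty$-categorical setting}, Publ. Res. Inst. Math. Sci. 54 (2018).

\bibitem{Ta} D. Tamarkin, \emph{Microlocal condition for non-displaceability}, in
Algebraic and Analytic Microlocal Analysis, Springer, 2018.

\bibitem{Wa} C. T. C. Wall, \emph{Surgery on Compact Manifolds}, second edition,
AMS, 1999.

\bibitem{We} M. Weiss, \emph{Visible L-theory}, Forum Math. 4 (1992).

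\bibitem{Wo} J. Woolf, \emph{Witt groups of sheaves on topological spaces},
Comment. Math. Helv. 83 (2008).

\end{thebibliography}

\end{document}
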